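\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{enumitem,hyperref}
\usepackage[margin=1.2in]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mV}{\mathcal{V}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mI}{\mathcal{I}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\newpar}{\vspace{0.15in}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\title{A Miyaoka--Yau inequality for oriented matroids}
\author{Claude}
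\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let \(M\) be a simple matroid and let \(Q\) be its Hirzebruch quadratic form. De Borbon and Panov proved that \(Q\le0\) on the cone over the matroid polytope when \(M\) is representable over \(\C\). We prove this inequality for oriented matroids of every rank, in a form that applies to all positive weights. The main step is a local-to-global theorem: the inequality holds for a matroid as soon as it holds for its minors of rank three. In rank three we use instantons on blowups of \(\CP^2\).

As an application, a simple oriented matroid of rank \(r\) on \(N\) elements has an element lying in at least \((1-2/r)N+1\) flats of rank two. This bound is attained in every rank.
\end{abstract}

\section{Introduction}

Let \(M\) be a simple matroid of rank \(r\) on a set \(E\) of \(N\) elements. The basic example is an essential arrangement of \(N\) hyperplanes in \(\CP^{r-1}\). A flat of rank \(k\) is called a \(k\)-flat, and the letter \(L\) always denotes a \(2\)-flat. For \(\ba\in\R^E\) and \(A\subset E\) we write \(a(A)=\sum_{i\in A}a_i\) and \(s=a(E)\).\newpar

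\noindent{\bf The quadratic form.}
The \emph{Hirzebruch quadratic form} of \(M\), introduced by de Borbon and Panov \cite[\S7]{dBP1}, is
\begin{equation}\label{eq:Q}
Q(\ba)=2(r-1)s^2-4r\sum_{L=\{i,j\}}a_ia_j-r\sum_{|L|\ge3}a(L)^2 .
\end{equation}
A vector \(\ba\in\R^E_{\ge0}\) is \emph{semistable} if \(a(F)\le (s/r)\rk F\) for every flat \(F\). These vectors form the cone over the matroid polytope. A positive vector is \emph{stable} if the inequality is strict for all non-empty proper flats.

The main theorem of \cite{dBP1} says that \(Q\le0\) on the semistable cone if \(M\) is representable over \(\C\). This fails for finite projective geometries. In \cite[\S7.4]{dBP1} it is conjectured to hold for pseudoline arrangements, that is, for oriented matroids of rank three.\newpar

\noindent{\bf Slopes.}
Let \(\ba\in\R^E_{>0}\). Consider the least concave function on \([0,r]\) whose graph lies above all the points \((\rk A,a(A))\), and let \(\mu_j\) be its slope on \([j-1,j]\). We call \(\mu_1\ge\dots\ge\mu_r>0\) the \emph{slopes} of \((M,\ba)\). Their sum is \(s\), and they are all equal exactly when \(\ba\) is semistable. The slopes of a \(2\)-flat are
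\begin{equation}\label{eq:muL}
\mu_1(L)=\max\Big\{\frac{a(L)}2,\ \max_{i\in L}a_i\Big\},\qquad \mu_2(L)=a(L)-\mu_1(L).
\end{equation}

\noindent{\bf The inequality.}
We say that \(M\) \emph{satisfies} \eqref{MY} if
\begin{equation}\label{MY}\tag{MY}
\sum_L\mu_1(L)\,\mu_2(L)\ \ge\ \sum_{j<k}\mu_j\mu_k\qquad\text{for all }\ba\in\R^E_{>0}.
\end{equation}
Since \(a(L)^2=4\mu_1(L)\mu_2(L)+(\mu_1(L)-\mu_2(L))^2\), this is equivalent to
\begin{equation}\label{eq:Qbound}
Q(\ba)\ \le\ 2\sum_{j<k}(\mu_j-\mu_k)^2-r\sum_{|L|\ge3}\big(\mu_1(L)-\mu_2(L)\big)^2 .
\end{equation}
The first sum vanishes for semistable weights. By continuity, \eqref{MY} therefore implies that \(Q\le0\) on the whole semistable cone.

\subsection{Main results}

\begin{theorem}\label{thm:main}
Let \(M\) be a simple matroid of any rank. Suppose that each simple rank three minor of \(M\) is orientable or representable over \(\C\). Then \(M\) satisfies \eqref{MY}.

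In particular, the Hirzebruch quadratic form of every simple oriented matroid is non-positive on the semistable cone.
\end{theorem}

Both orientability and representability pass to minors. Thus Theorem \ref{thm:main} contains the main theorem of \cite{dBP1}, and it proves the conjectured inequality for arrangements of pseudohyperplanes in all dimensions. The passage to arbitrary rank is a statement about all matroids.

\begin{theorem}\label{thm:local}
If every simple rank three minor of a simple matroid \(M\) satisfies \eqref{MY}, then so does \(M\).
\end{theorem}

For equal weights we obtain the following. Let \(t_i\) be the number of \(2\)-flats that contain \(i\).

\begin{corollary}\label{cor:equal}
Let \(M\) be as in Theorem \ref{thm:main}.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If \(|F|\le (N/r)\rk F\) for every flat \(F\), then \(\sum_L|L|\ge(1-2/r)N^2+N\).
\item With no assumption on the sizes of the flats,
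\[
\sum_{i\in E}\frac1{N+1-t_i}\ \ge\ \frac r2 .
\]
In particular, \(t_i\ge(1-2/r)N+1\) for some \(i\).
\end{enumerate}
\end{corollary}

An irreducible reflection arrangement has \(t_i=(1-2/r)N+1\) for all \(i\) \cite[Theorem 6.97]{OT}, and equal weights on it are stable \cite[\S7.3]{dBP1}. So Theorem \ref{thm:main} and Corollary \ref{cor:equal} are sharp for oriented matroids in every rank.

The conjecture in \cite{dBP1} has a second part: a pseudoline arrangement for which \(Q\) vanishes at a stable weight should be stretchable. We do not prove that part. What we obtain about equality is Proposition \ref{prop:equality}.

\subsection{Sketch of the proof}

\noindent{\bf Critical weights.}
The left hand side of \eqref{MY} is a \(C^1\) function of the weights. For a minimal counterexample, its minimum on the matroid polytope is attained in the interior. There all its partial derivatives are equal.\newpar

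\noindent{\bf Reduction to rank three.}
We contract one element \(i\). The two sums over \(2\)-flats, for \(M\) and for \(M/i\), are related by an identity whose error term is a sum over the \(3\)-flats through \(i\). The rank three inequality makes each summand non-negative. The difficulty is that the induced weights on \(M/i\) need not be semistable. We cut \(M/i\) along a destabilizing flat \(F/i\) and apply induction to \(M/F\) with the induced weights, but to \(F\) with the original ones.\newpar

\noindent{\bf Rank three.}
From a counterexample we construct \(k\) disjoint smooth spheres of self-intersection \(-m\) in a blowup of \(\CP^2\), with \(k>3m\). The pullback of \(T\CP^2\) defines an \(SO(3)\)-bundle that is non-trivial on each sphere and carries an instanton of energy \(3\). When the metric is stretched around the spheres, each of them retains energy at least \(1/m\), which is a contradiction.

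\subsection{Context and earlier work}

For complex line arrangements, inequalities of this type go back to Hirzebruch \cite{Hir}, Langer \cite{Lan} and Panov \cite{Pan}. The two cases in \eqref{eq:muL} are those of Langer's local orbifold Euler numbers. The proof in higher dimensions in \cite{dBP1} uses parabolic bundles, and a shorter one by tight frames is given in \cite{dBP2}. Equality is characterized in \cite{dBP2,dBP3,dBPV}. All these arguments start from a linear representation of the matroid. In the direction of Corollary \ref{cor:equal}(ii), Kroeker and Lund \cite{KL} have extended the weak Dirac bound to point configurations of any affine dimension.

We borrow several ideas. The induced weights on \(M/i\) refine those of \cite[\S7.1]{dBP1}. Lemmas \ref{lem:localize} and \ref{lem:plane} give a weighted analogue of Abe's \(b_2\)-inequality \cite{Abe}, and localization at the \(3\)-flats through a hyperplane is used in the same way by Abe and Yoshinaga \cite{AY}. The slopes are those of the principal partition of a matroid \cite{Fuj}.

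Ruberman and Starkston \cite{RS} showed that pseudolines extend to spheres in \(\CP^2\), and Lemma \ref{lem:complexify} is a version of their construction. For other topological restrictions on arrangements see \cite{RS,GP}. The pullback tangent bundle is the one used in \cite{Pan,dBP1}. The use of instantons whose energy is quantized by lens spaces goes back to Fintushel and Stern \cite{FS}.

\subsection{Outline}

Section \ref{sec:weighted} sets up weighted matroids, and Section \ref{sec:local} proves Theorem \ref{thm:local}. Section \ref{sec:gauge} contains the gauge theory. Section \ref{sec:rank3} treats rank three and completes the proof of Theorem \ref{thm:main}. Section \ref{sec:equal} proves Corollary \ref{cor:equal}.

\section{Weighted matroids}\label{sec:weighted}

In Section \ref{sec:defs} we rewrite \eqref{MY} and introduce the induced weights. In Section \ref{sec:cut} we cut a matroid along a flat. In Section \ref{sec:crit} we describe minimal counterexamples.

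Weights are positive unless we say otherwise. For a flat \(F\) we write \(M|F\) for the restriction and \(M/F\) for the simplified contraction. When parallel elements are identified, their weights are added. This does not change the slopes.

\subsection{Basic definitions}\label{sec:defs}

Set
\[
\varphi(L)=\mu_1(L)\mu_2(L),\qquad c(M,\ba)=\sum_L\varphi(L),\qquad R(M,\ba)=s^2-2c(M,\ba).
\]
We omit \(\ba\) when it is understood. Then \eqref{MY} reads
\[
R(M,\ba)\le\mu_1^2+\dots+\mu_r^2 ,
\]
and it is an equality if \(r\le2\).

The least possible length of a sum of plane vectors of lengths \(a_i\), \(i\in L\), is \(\mu_1(L)-\mu_2(L)\). Giving these vectors arguments \(2\theta_i\), we find
\begin{equation}\label{eq:angles}
\varphi(L)=\max_{\theta\in\R^L}\ \sum_{\{i,j\}\subset L}a_ia_j\sin^2(\theta_i-\theta_j).
\end{equation}

Call \(i\) \emph{dominant} in \(L\) if \(a_i>a(L)/2\). With \(x_+=\max\{x,0\}\), we have
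\[
\varphi(L)=\frac{a(L)^2}4-\sum_{i\in L}\Big(a_i-\frac{a(L)}2\Big)_+^2 .
\]
So \(\varphi(L)\) is \(C^1\) and homogeneous of degree two, with
\begin{equation}\label{eq:b}
b_{iL}:=\frac{\partial\varphi(L)}{\partial a_i}=
\begin{cases}\mu_2(L)&\text{if \(i\) is dominant in \(L\),}\\ \mu_1(L)&\text{for the other \(i\in L\).}\end{cases}
\end{equation}
In both cases
\begin{equation}\label{eq:bprop}
\varphi(L)=b_{iL}\big(a(L)-b_{iL}\big),\qquad \max_{j\in L\setminus\{i\}}a_j\le b_{iL}\le a(L)-a_i\le2b_{iL}.
\end{equation}
Put \(z_{iL}=a(L)-a_i-b_{iL}\ge0\). The \(2\)-flats through \(i\) partition \(E\setminus\{i\}\), so we may define
\begin{equation}\label{eq:lambda}
\lambda_i=s-\sum_{L\ni i}b_{iL}=a_i+\sum_{L\ni i}z_{iL}.
\end{equation}
Then \(\partial R/\partial a_i=2\lambda_i\), and \(R=\sum_ia_i\lambda_i\) by Euler's identity.

\subsection{Cutting along a flat}\label{sec:cut}

\begin{lemma}\label{lem:slopes}
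Let \(t_0>0\) and suppose that \(F\subset E\) maximizes \(a(A)-t_0\rk A\). Then \(F\) is a flat. The slopes of \(M\) are those of \(M|F\), which are \(\ge t_0\), followed by those of \(M/F\), which are \(\le t_0\).
\end{lemma}

\begin{proof}
The set \(F\) is closed because the weights are positive. The slopes are determined by the function
\[
g_M(t)=\max_A\big(a(A)-t\rk A\big)=\sum_j(\mu_j-t)_+,\qquad t\ge0 .
\]
Submodularity, in the form \(\rk A\ge\rk(A\cap F)+\rk(A\cup F)-\rk F\), gives \(g_M\le g_{M|F}+g_{M/F}\).

For \(t\ge t_0\) the choice of \(F\) gives \(g_{M/F}(t)=0\), and taking \(A\subset F\) shows that equality holds. For \(t\le t_0\) it gives \(g_{M|F}(t)=a(F)-t\rk F\), and taking \(A\supset F\) shows that equality holds. The assertions follow.
\end{proof}

\begin{lemma}\label{lem:cut}
For every flat \(F\),
\[
\textup{(i)}\ \ R(M)\le R(M|F)+R(M/F),\qquad\quad
\textup{(ii)}\ \ \sum_{j\notin F}a_j\lambda_j\le R(M/F).
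\]
\end{lemma}

\begin{proof}
Two elements of \(E\setminus F\) with distinct images in \(M/F\) span a \(2\)-flat \(L\) that is disjoint from \(F\) and maps injectively into a \(2\)-flat of \(M/F\). Choose optimal angles in \eqref{eq:angles} for each \(2\)-flat of \(M/F\), and pull them back to these flats \(L\). This gives
\[
\sum_{L\cap F=\emptyset}\varphi(L)\ge c(M/F).
\]
Next, each pair \((k,j)\) with \(k\in F\) and \(j\notin F\) lies in exactly one \(L\), and \(L\cap F=\{k\}\). So the numbers \(a_k(a(L)-a_k)\), over all \(L\) that meet \(F\) in a single element \(k\), add up to \(a(F)(s-a(F))\).

For such \(L\) we have \(\varphi(L)\ge a_k(a(L)-a_k)\) by \eqref{eq:angles}. Hence
\[
c(M)\ge c(M|F)+a(F)(s-a(F))+c(M/F),
\]
which is (i). For (ii), use \(b_{jL}\ge a_k\) when \(L\cap F=\{k\}\), and \(\sum_{j\in L}a_jb_{jL}=2\varphi(L)\) when \(L\cap F=\emptyset\). We get
\[
\sum_{j\notin F}a_j(s-\lambda_j)\ge a(F)(s-a(F))+2c(M/F),
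\]
which rearranges to (ii).
\end{proof}

\subsection{Critical weights}\label{sec:crit}

\begin{lemma}\label{lem:crit}
Suppose that \(M\) does not satisfy \eqref{MY} but that all its proper simple minors do. Then there are a stable weight with \(s=r\) and a number \(\lambda>1\) such that \(\lambda_i=\lambda\) for all \(i\).
\end{lemma}

\begin{proof}
If a positive weight is not stable, then \(a(A)-(s/r)\rk A\) is maximized by a non-empty proper flat. Lemmas \ref{lem:slopes} and \ref{lem:cut}(i) then give the inequality for this weight. So a violating weight is stable, and the maximum of \(R\) on the polytope
\[
\{\ba\in\R^E_{\ge0}\ :\ s=r,\ a(F)\le\rk F\text{ for all flats }F\}
\]
is greater than \(r\).

Take a maximum point. It has no zero component, since otherwise the restriction of \(M\) to its support would violate \eqref{MY}. So it is a violating weight, hence stable, hence an interior point of the polytope in the hyperplane \(\{s=r\}\). All the derivatives \(2\lambda_i\) therefore have the same value \(2\lambda\), and \(r\lambda=R>r\).
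\end{proof}

\section{Reduction to rank three}\label{sec:local}

In Section \ref{sec:contr} we compare \(M\) with the contraction of one element. In Section \ref{sec:key} we prove the key estimate, and in Section \ref{sec:pflocal} we deduce Theorem \ref{thm:local}.

\subsection{Contracting an element}\label{sec:contr}

Fix \(i\in E\). The elements of \(M/i\) are the \(2\)-flats \(L\ni i\). We give them the \emph{induced weights} \(\bb=(b_{iL})\), whose sum is \(s-\lambda_i\). Define
\[
\Delta_i(M)=\lambda_i^2+R(M/i,\bb)-R(M,\ba).
\]

\begin{lemma}\label{lem:localize}
We have \(\Delta_i(M)=\sum_G\Delta_i(M|G)\), where \(G\) runs over the \(3\)-flats that contain \(i\).
\end{lemma}

\begin{proof}
By definition, \(\frac12\Delta_i(M)=c(M)-c(M/i)-\lambda_i\sum_{L\ni i}b_{iL}\). Expand \(\lambda_i\) by \eqref{eq:lambda}, and note that \((a_i+z_{iL})b_{iL}=\varphi(L)\) by \eqref{eq:bprop}. The result is
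\[
\tfrac12\Delta_i(M)=\sum_{L\not\ni i}\varphi(L)-c(M/i)-\sum_{\substack{L,L'\ni i\\ L\ne L'}}z_{iL}\,b_{iL'} .
\]
A \(2\)-flat avoiding \(i\), a \(2\)-flat of \(M/i\), and an ordered pair of distinct \(2\)-flats through \(i\) each determine a unique \(3\)-flat \(G\ni i\). The corresponding term is the same for \(M\) and for \(M|G\).
\end{proof}

\begin{lemma}\label{lem:plane}
If \(M\) has rank three and satisfies \eqref{MY}, then \(\Delta_i(M)\ge0\).
\end{lemma}

\begin{proof}
Let \(\beta_1\ge\beta_2\) be the slopes of \((M/i,\bb)\). Let \(x_1\ge x_2\ge x_3\) be the numbers \(\lambda_i,\beta_1,\beta_2\) in decreasing order, so that \(x_1+x_2+x_3=s\).

We have \(a_i\le\lambda_i\). For \(j\ne i\) we have \(a_j\le b_{iL}\le\beta_1\), where \(L\) is spanned by \(i\) and \(j\). So every element has weight at most \(x_1\).

If \(i\in L\), then \(a(L)=a_i+z_{iL}+b_{iL}\le\lambda_i+\beta_1\). If \(i\notin L\), the elements of \(L\) lie in distinct \(2\)-flats through \(i\), so \(a(L)\le\beta_1+\beta_2\) by \eqref{eq:bprop}. So every \(2\)-flat has weight at most \(x_1+x_2\).

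By the definition of the slopes, \(\mu_1\le x_1\) and \(\mu_1+\mu_2\le x_1+x_2\). Thus \((x_j)\) majorizes \((\mu_j)\), and
\[
R(M)\le\sum\mu_j^2\le\sum x_j^2=\lambda_i^2+R(M/i,\bb).\qedhere
\]
\end{proof}

\subsection{Key estimate}\label{sec:key}

\begin{proposition}\label{prop:key}
Suppose that all proper simple minors of \(M\), and all its restrictions to \(3\)-flats, satisfy \eqref{MY}. Let \(\ba\) be stable with \(s=r\), and let \(i\) be an element with \(\lambda_i\ge1\). Then there is \(\varepsilon\) with \(0\le2\varepsilon<r\) such that
\begin{equation}\label{eq:key}
R(M,\ba)\le r+2\varepsilon(\lambda_i-1).
\end{equation}
The inequality is strict if \((M/i,\bb)\) has a slope greater than \(1\).
\end{proposition}

\begin{proof}
On subsets of \(M/i\), the function \(b(A)-\rk A\) vanishes at the empty set and equals \(1-\lambda_i\le0\) at the whole set. So it is maximized at \(F/i\) for some proper flat \(F\ni i\) of \(M\). If \((M/i,\bb)\) has a slope greater than \(1\), then the maximum is positive and \(\rk F\ge2\). Set
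\[
\varepsilon=\sum_{L\ni i,\ L\not\subset F}z_{iL}.
\]
By \eqref{eq:bprop} we have \(2z_{iL}\le a(L)-a_i\), so \(0\le2\varepsilon\le r-a(F)<r\). By \eqref{eq:lambda}, the value of \(\lambda_i\) for \(M|F\) is \(\lambda_i-\varepsilon\).

Lemmas \ref{lem:localize} and \ref{lem:plane} give \(\Delta_i(M)\ge\Delta_i(M|F)\). Combining this with Lemma \ref{lem:cut}(i) for the flat \(F/i\) of \((M/i,\bb)\), we obtain
\begin{equation}\label{eq:key1}
\begin{aligned}
R(M,\ba)-R(M|F,\ba)&\le\lambda_i^2-(\lambda_i-\varepsilon)^2+R(M/i,\bb)-R\big((M|F)/i,\bb\big)\\
&\le2\lambda_i\varepsilon-\varepsilon^2+R(M/F,\bb).
\end{aligned}
\end{equation}

The slopes of \((M|F,\ba)\) are \(<1\), because \(\ba\) is stable. Those of \((M/F,\bb)\) are \(\le1\), by Lemma \ref{lem:slopes}. Write these \(r\) numbers together as \(1-d_1,\dots,1-d_r\), with \(d_j\ge0\). Their sum is
\[
a(F)+\sum_{L\ni i,\ L\not\subset F}\big(a(L)-a_i-z_{iL}\big)=r-\varepsilon ,
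\]
so \(\sum d_j=\varepsilon\). Both \(M|F\) and \(M/F\) are proper minors, hence
\begin{equation}\label{eq:key2}
R(M|F,\ba)+R(M/F,\bb)\le\sum_j(1-d_j)^2\le r-2\varepsilon+\varepsilon^2 .
\end{equation}
If \(\rk F\ge2\), then at least two \(d_j\) are positive and the last inequality is strict. Equations \eqref{eq:key1} and \eqref{eq:key2} give \eqref{eq:key}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:local}}\label{sec:pflocal}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Let \(M\) be a counterexample with the fewest elements. The hypothesis passes to minors, so Lemma \ref{lem:crit} and Proposition \ref{prop:key} apply. For the weight of Lemma \ref{lem:crit} we have \(R=r\lambda\), and \eqref{eq:key} becomes
\[
r(\lambda-1)\le2\varepsilon(\lambda-1).
\]
This is impossible, since \(\lambda>1\) and \(2\varepsilon<r\).
\end{proof}

The same estimate shows that equality is inherited. For complex arrangements, compare the localization result in \cite[\S4.3]{dBP2}.

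\begin{proposition}\label{prop:equality}
Let \(M\) be as in Theorem \ref{thm:local}, with \(r\ge3\), and suppose that equality holds in \eqref{MY} at a stable weight \(\ba\). Then for every \(i\) the induced weight on \(M/i\) is semistable and gives equality. Equality also holds for \((M|G,\ba)\), for every \(3\)-flat \(G\).
\end{proposition}

\begin{proof}
Normalize so that \(s=r\). By Theorem \ref{thm:local}, \(\ba\) is an interior maximum of \(R\) on the matroid polytope, so \(\lambda_i=1\) for all \(i\). Then \eqref{eq:key} is an equality, so the slopes of \((M/i,\bb)\) are at most \(1\). Their sum is \(r-1\), so they all equal \(1\). Now
\[
0\le\Delta_i(M)=1+R(M/i,\bb)-r\le0 .
\]
Hence \(R(M/i,\bb)=r-1\), and \(\Delta_i(M|G)=0\) for every \(3\)-flat \(G\ni i\). The last line of the proof of Lemma \ref{lem:plane} gives equality for \(M|G\).
\end{proof}

\section{Instantons and disjoint spheres}\label{sec:gauge}

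In Section \ref{sec:gen} we state the results that we need from gauge theory. In Section \ref{sec:exist} we show that an instanton of energy \(3\) exists for all metrics in a certain chamber. In Section \ref{sec:neck} we use it to bound a number of disjoint spheres.

\subsection{General theory}\label{sec:gen}

Let \(X=\CP^2\#n\overline{\CP}{}^2\) with \(n\ge1\), and let \(h,e_1,\dots,e_n\) be the standard basis of \(H^2(X,\Z)\cong H_2(X,\Z)\). The \emph{forward cone} is \(\{x\in H^2(X,\R):x^2>0,\ x\cdot h>0\}\). Any two of its elements have positive product. The \emph{period point} of a Riemannian metric is the class of square \(1\) in this cone that is represented by a self-dual harmonic form.

Let \(P\) be the \(SO(3)\)-bundle on \(X\) with \(w_2(P)=h\bmod2\) and \(p_1(P)=-3\). Its \emph{walls} are the hyperplanes \(\zeta^\perp\) with \(\zeta\equiv h\bmod 2\) and \(-3\le\zeta^2<0\). Since \(\zeta^2\equiv1\bmod4\), these classes are, up to sign,
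\begin{equation}\label{eq:wall}
\zeta=dh-2\sum_pn_pe_p,\qquad d>0\text{ odd},\qquad 4\sum_pn_p^2=d^2+3 .
\end{equation}
The walls are locally finite in the forward cone and cut it into open \emph{chambers}. Let \(\mC\) be the chamber of \(h\). It consists of the \(x\) in the forward cone with \(\zeta\cdot x>0\) for all \(\zeta\) as in \eqref{eq:wall}.

For an anti-self-dual (ASD) connection \(A\), the Chern--Weil form \(-p_1(A)\) is a fixed positive multiple of \(|F_A|^2\,d\mathrm{vol}\). We call its integral over a subset the \emph{energy} of \(A\) on that subset. An ASD connection on \(P\) has total energy \(3\), and the moduli space has expected dimension \(-2p_1-3(1+b^+)=0\). We use three known results.

\begin{enumerate}[label=\textup{(G\arabic*)}]
\item\label{G1} \emph{Uhlenbeck compactness} \cite[\S4.4]{DK}. A sequence of ASD connections on \(P\), for a convergent sequence of metrics, has a subsequence converging modulo gauge to an ASD connection on \(P\). (There is no bubbling, because a bubble has energy at least \(4\).) A sequence of ASD connections on a fixed open manifold, with energy tending to zero, has a subsequence converging to a flat connection, modulo gauge and smoothly on compact sets.
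\item\label{G2} \emph{Chamber invariance} \cite{Kot,KM}, see also \cite[\S2.1]{Got}. For a generic metric with period point in a chamber, the moduli space is a finite set of irreducible regular points. Their signed number depends only on the chamber.
\item\label{G3} \emph{Donaldson's theorem} \cite{Don}, \cite[Chapter 6]{DK}. Suppose that \(X\) is a projective surface with a Hodge metric whose class lies on no wall. Then the moduli space is the set of stable rank two bundles \(\mE\) with \(c_1=h\) and \(c_2=1\). The point \(\mE\) is regular if \(H^2(\End_0\mE)=0\).
\end{enumerate}

\subsection{Existence of an instanton}\label{sec:exist}

The next lemma reflects the known value of the simplest Donaldson invariant of \(\CP^2\) \cite{Kot}. We include the calculation on the blowup.

\begin{lemma}\label{lem:exist}
For every metric with period point in \(\mC\), there is an ASD connection on \(P\).
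\end{lemma}

\begin{proof}
Realize \(X\) as the blowup \(\pi:X\to\CP^2\) at \(n\) distinct points, with canonical class \(K\). For a small rational \(\tau>0\), the class \(\omega=h-\tau\sum e_p\) is ample and lies in \(\mC\). We take \(n\tau<1/2\), so that \(K\cdot\omega<0\). We claim that \(\mV=\pi^*T\CP^2(-1)\) is the only \(\omega\)-stable bundle with \(c_1=h\) and \(c_2=1\). Such bundles have slope \(1/2\).

Suppose that \(\mO(dh+\sum n_pe_p)\) has a non-zero map to \(\mV\). Then \(d\le0\), because \(H^0(T\CP^2(-2))=0\). On a general curve of class \(h-e_p\) the bundle \(\mV\) restricts to \(\mO(1)\oplus\mO\), so \(d+n_p\le1\). The degree of the line bundle is thus at most \(d+n\tau(1-d)<1/2\). So \(\mV\) is stable.

Let \(\mE\) be any stable bundle with these Chern classes. Then \(\chi(\mE)=3\) and \(H^2(\mE)=\Hom(\mE,K)^*=0\). So \(\mE\) has a non-zero section, which gives an extension
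\[
0\to\mO(D)\to\mE\to\mI_Z(h-D)\to0
\]
with \(D\ge0\), \(D\cdot\omega<1/2\) and \(Z\) of finite length. A non-exceptional irreducible curve has degree at least \(1-n\tau>1/2\). Therefore \(D=\sum n_pe_p\), and \(1=c_2(\mE)=\sum n_p^2+\operatorname{length}Z\). There are three cases.
\begin{itemize}
\item \(D=e_p\) and \(Z=\emptyset\). The extension group is \(H^1(\mO(2e_p-h))\). It has dimension one, since this line bundle has \(h^0=h^2=0\) and \(\chi=-1\).
\item \(D=0\) and \(Z\) is a point on no exceptional curve. The extension group is dual to \(H^1(\mI_Z(K+h))\). It has dimension one, since \(H^0(K+h)=H^1(K+h)=0\).
\item \(D=0\) and \(Z\) is a point on the curve \(e_p\). Then \(\mO(h-e_p)\subset\mI_Z(h)\) lifts to \(\mE\), since \(H^1(\mO(e_p-h))=0\). This contradicts stability.
\end{itemize}
For each point of \(\CP^2\), the bundle \(T\CP^2(-1)\) has a section with a single simple zero at that point. Pulling back these sections exhibits \(\mV\) as a non-split extension in each instance of the first two cases. So \(\mE\cong\mV\), and the claim is proved.

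By stability, \(H^2(\End_0\mV)=H^0(\End_0\mV\otimes K)^*=0\). By \ref{G3}, the moduli space is one regular point. By \ref{G1} and the implicit function theorem, the same holds for nearby metrics. By \ref{G2}, the moduli space is non-empty for generic metrics with period point in \(\mC\). By \ref{G1}, it is non-empty for all of them.
\end{proof}

\subsection{Stretching the necks}\label{sec:neck}

\begin{proposition}\label{prop:spheres}
Let \(S_1,\dots,S_k\subset X\) be disjoint smoothly embedded oriented spheres with \(S_\alpha\cdot h=1\) and \(S_\alpha^2=-m<0\). If the class \(\xi=mh+\sum_\alpha S_\alpha\) lies in \(\mC\), then \(k\le3m\).
\end{proposition}

\begin{proof}
Suppose that \(k>3m\). Let \(W\subset H^2(X,\R)\) be the orthogonal complement of the spheres. Note that \(\xi\in W\).

\emph{Step 1: the intersection of \(W\) with the forward cone lies in \(\mC\).} Let \(\zeta\) be as in \eqref{eq:wall} and let \(\zeta'\) be its orthogonal projection to \(W\). Each \(\zeta\cdot S_\alpha\) is odd, so
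\[
(\zeta')^2=-3+\frac1m\sum_\alpha(\zeta\cdot S_\alpha)^2\ge-3+\frac km>0 .
\]
Since \(\zeta'\cdot\xi=\zeta\cdot\xi>0\), the class \(\zeta'\) is in the forward cone. Hence \(\zeta\cdot x=\zeta'\cdot x>0\) for every \(x\in W\) in the forward cone.

\emph{Step 2: the metrics.} Choose disjoint closed tubular neighbourhoods \(N_\alpha\) of the spheres. The boundary \(Y_\alpha\) of \(N_\alpha\) is a lens space with fundamental group \(\Z/m\). Fix a metric that is a product near each \(Y_\alpha\). For integers \(T\ge1\), let \(g_T\) be obtained by inserting necks \([0,T]\times Y_\alpha\). Let \(\omega_T\) be the harmonic form representing the period point. It is self-dual and has \(L^2\)-norm \(1\). We claim that \([\omega_T]\in\mC\) for a sequence \(T\to\infty\).

The class \(\xi\) vanishes on each \(N_\alpha\), so it is represented by a fixed closed form supported away from the \(N_\alpha\) and the necks. Hence \([\omega_T]\cdot\xi\) is bounded. As \(\xi^2>0\), a subsequence of \([\omega_T]\) converges to a class \(x\) of square \(1\) in the forward cone.

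On \(N_\alpha\cup([0,\infty)\times Y_\alpha)\), the space of \(L^2\) harmonic \(2\)-forms is isomorphic to the image of \(H^2_c\) in \(H^2\) \cite[Proposition 4.9]{APS}. This image is a line on which the intersection form is negative, so a generator is an anti-self-dual form. On the end it has an exponentially decaying primitive. Cutting off this primitive gives closed forms \(\eta_T\) on \(X\) that represent \(S_\alpha\) and satisfy \(\|\eta_T^+\|_{L^2}\to0\). So
\[
[\omega_T]\cdot S_\alpha=\int_X\omega_T\wedge\eta_T^+\to0 .
\]
Thus \(x\in W\). By Step 1 it lies in the open set \(\mC\), and the claim follows.

\emph{Step 3: the energy near a sphere.} By Lemma \ref{lem:exist}, there are \(g_T\)-ASD connections \(A_T\) on \(P\) along our sequence. We pass to subsequences freely. For each \(\alpha\), some segment \([j,j+1]\times Y_\alpha\) of the neck, with \(j=j(\alpha,T)\), has energy at most \(3/T\). By \ref{G1}, the restrictions of \(A_T\) to the interiors of these segments converge modulo gauge to a flat connection \(\Gamma\). Put
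\[
U=N_\alpha\cup\big([0,j+\tfrac12]\times Y_\alpha\big),
\]
and let \(\kappa_\alpha\ge0\) be the limit of the energy of \(A_T\) on \(U\). Then \(\sum_\alpha\kappa_\alpha\le3\).

Using a cutoff function, change \(A_T|_U\) to a connection \(A'_T\) that equals \(\Gamma\) near \(\partial U\). This changes the Chern--Weil integral by \(o(1)\), so \(-\int_Up_1(A'_T)\to\kappa_\alpha\).

The holonomy of \(\Gamma\) is cyclic, so \(\Gamma\) reduces to \(SO(2)\). Since \(H^2(U,\Z)\to H^2(\partial U,\Z)\) is onto, \(\Gamma\) extends to an \(SO(2)\)-connection \(B\) on \(U\). The Euler form of \(B\) has compact support, and its integral over \(S_\alpha\) is an integer \(\ell\). Therefore \(\int_Up_1(B)=-\ell^2/m\). The connections \(A'_T\) and \(B\) glue to a connection on an \(SO(3)\)-bundle over the double of \(U\), so their Chern--Weil integrals differ by an integer. We conclude that \(\kappa_\alpha\in\frac1m\Z\).

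If \(\kappa_\alpha=0\), then by \ref{G1} the bundle \(P\) has a flat connection over the interior of \(N_\alpha\). As \(N_\alpha\) is simply connected, \(P\) is then trivial on \(S_\alpha\), contrary to \(w_2(P)\cdot S_\alpha\ne0\). Hence \(\kappa_\alpha\ge1/m\) for every \(\alpha\). This gives \(k/m\le3\), a contradiction.
\end{proof}

\section{Matroids of rank three}\label{sec:rank3}

In Sections \ref{sec:cx} and \ref{sec:copies}, \(M\) is a simple matroid of rank three that is orientable or representable over \(\C\). We first realize \(M\) by spheres in \(\CP^2\), and then replace integer weights by disjoint copies of these spheres. In Section \ref{sec:pfmain} we prove Theorem \ref{thm:main}.

\subsection{Complexification}\label{sec:cx}

\begin{lemma}\label{lem:complexify}
There are smooth functions \(F_i:\C\to\C\) for \(i\in E\), and distinct points \(x_L\in\C\) indexed by the \(2\)-flats, with the following properties.
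\begin{enumerate}[label=\textup{(\roman*)}]
\item If \(i\ne j\) span \(L\), then \(F_i(x)=F_j(x)\) if and only if \(x=x_L\).
\item Near \(x_L\), the \(F_i\) with \(i\in L\) are complex affine with distinct derivatives.
\item Outside a compact set, all the \(F_i\) are complex affine with distinct derivatives.
\end{enumerate}
\end{lemma}

\begin{proof}
For a complex line arrangement, write the lines as graphs in generic affine coordinates.

An oriented matroid of rank three is represented by a pseudoline arrangement, and hence by a wiring diagram \cite[Chapter 6]{BLSWZ}. So there are smooth functions \(f_i:\R\to\R\) and distinct real numbers \(x_L\) that satisfy the real versions of (i) and (ii). The order of the wires is reversed between the two ends. We can therefore arrange that \(f_i(u)=c_iu+g_i(u)\), with distinct constants \(c_i\) and compactly supported \(g_i\). Since \(f_i-f_j\) has only one zero \(x_L\), its derivative there has the sign of \(c_i-c_j\).

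Choose smooth compactly supported \(\chi_0,\chi_1:\R\to[0,1]\) such that \(\chi_0=1\) near \(0\), \(\chi_0=0\) outside \((-1,1)\), and \(\chi_1=1\) on \([-1,1]\). For \(x=u+\sqrt{-1}\,v\) put
\[
F_i(x)=c_ix+\chi_1(v)g_i(u)+\sqrt{-1}\,v\,\chi_0(v)g_i'(u).
\]
Properties (ii) and (iii) are clear. For \(|v|\ge1\), the imaginary part of \(F_i-F_j\) is \((c_i-c_j)v\ne0\). For \(|v|\le1\), the real part is \(f_i(u)-f_j(u)\), which vanishes only at \(u=x_L\). There the imaginary part is \(v\) times a convex combination of \(c_i-c_j\) and \(f_i'(x_L)-f_j'(x_L)\), so it vanishes only for \(v=0\). This proves (i).
\end{proof}

If a smooth function \(\C\to\C\) is complex affine outside a compact set, then the closure of its graph is a smoothly embedded sphere in \(\CP^2\). This sphere meets the line at infinity once and positively, so its class is \(h\).

\subsection{From weights to disjoint spheres}\label{sec:copies}

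\begin{lemma}\label{lem:copies}
Let \(\ba\) be a positive integer weight with sum \(k\), and let \(m\) be a positive integer. Suppose that, for every \(i\), we have \(k-2\lambda_i\le m\) and there is a \(2\)-flat \(L_i\ni i\) in which \(i\) is not dominant. Then some \(\CP^2\#n\overline{\CP}{}^2\) contains \(k\) disjoint smoothly embedded spheres \(S\) with \(S\cdot h=1\) and \(S^2=-m\), whose classes add up to
\[
kh-\sum_pw_pe_p\qquad\text{with}\qquad0\le w_p\le\max_La(L).
\]
\end{lemma}

\begin{proof}
\emph{The copies.} For \(i\in L\) put \(\ell_{iL}=\min\{a_i,\,a(L)-a_i\}\). This equals \(\mu_2(L)\) if \(i\) is dominant in \(L\), and \(a_i\) otherwise. In particular, \(\sum_{i\in L}\ell_{iL}=2\mu_2(L)\).

Take a disc about \(0\in\C\) so small that its translates by the \(x_L\) are disjoint. Choose a smooth function \(\rho:\C\to\C\) with \(|\rho|\le1\) that equals \(1\) outside this disc and has exactly two zeros, \(0\) and \(q\). We require \(\rho\) to be a constant multiple of \(x\) near \(0\), and of \(\bar x-\bar q\) near \(q\). Such a function exists because the two zeros have opposite degrees.

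For small \(\delta>0\) and \(\alpha=1,\dots,a_i\), let \(\Sigma_{i\alpha}\subset\CP^2\) be the closure of the graph of
\[
F_i(x)+\alpha\delta\,(x-x_{L_i})\prod_{\substack{L\ni i,\ L\ne L_i\\ \alpha\le\ell_{iL}}}\rho(x-x_L).
\]
These are \(k\) spheres of class \(h\), and they meet the line at infinity in distinct points. Let \(p_L=(x_L,F_i(x_L))\), where \(i\in L\). The spheres through \(p_L\) are exactly the \(\Sigma_{i\alpha}\) with \(i\in L\) and \(\alpha\le\ell_{iL}\). There are \(2\mu_2(L)\) of them, and they are holomorphic near \(p_L\).

\emph{Their intersections.} If \(i\ne j\) span \(L\), then for small \(\delta\) the spheres \(\Sigma_{i\alpha}\) and \(\Sigma_{j\beta}\) meet exactly once, at or near \(p_L\). The intersection is transverse and positive.

Now consider \(\Sigma_{i\alpha}\) and \(\Sigma_{i\beta}\) with \(\alpha<\beta\). At any \(x\), at most one of the factors \(\rho(x-x_L)\) differs from \(1\). So the difference of the two functions is locally \(\delta(x-x_{L_i})\) times one of
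\[
\beta-\alpha,\qquad\beta-\alpha\rho(x-x_L),\qquad(\beta-\alpha)\rho(x-x_L).
\]
The first two never vanish, and the third occurs when \(\beta\le\ell_{iL}\). Hence the two spheres meet transversely, positively at those \(p_L\) that lie on both, and negatively at all their other common points.

Perturb the spheres slightly, away from the points \(p_L\), so that no other point lies on three of them. This preserves the number and the signs of the intersections of each pair.

\emph{The blowup.} Blow up all the \(p_L\) and all the other intersection points. At one of the latter we use complex coordinates, compatible with the orientation of \(\CP^2\), in which the two branches are the axes. If the intersection is positive, both classes change by \(-e_p\). If it is negative, one branch has the opposite orientation, and the classes change by \(-e_p\) and \(+e_p\).

The proper transforms \(S_{i\alpha}\) are disjoint spheres, and their sum is \(kh-\sum w_pe_p\). Here \(w_p=2\mu_2(L)\) at \(p_L\), \(w_p=2\) at the other positive points, and \(w_p=0\) at the negative ones. By disjointness,
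\[
S_{i\alpha}^2=S_{i\alpha}\cdot\sum_{j,\beta}S_{j\beta}=k-\sum_{p\in\Sigma_{i\alpha}}w_p .
\]
For \(L\ni i\), the positive points at or near \(p_L\) contribute to the last sum as follows.
\begin{itemize}
\item If \(L\) has no dominant element, only \(p_L\) contributes, and it gives \(2\mu_2(L)=2\mu_1(L)\).
\item If \(i\) is dominant in \(L\), then \(\Sigma_{i\alpha}\) either passes through \(p_L\) or meets the \(\mu_2(L)\) copies of the other elements of \(L\) at double points. Either way the contribution is \(2\mu_2(L)\).
\item If \(j\ne i\) is dominant in \(L\), then \(\Sigma_{i\alpha}\) passes through \(p_L\) and meets \(\mu_1(L)-\mu_2(L)\) copies of \(j\) at double points. The contribution is \(2\mu_1(L)\).
\end{itemize}
By \eqref{eq:b}, the contribution is \(2b_{iL}\) in each case. By \eqref{eq:lambda}, \(S_{i\alpha}^2=2\lambda_i-k\ge-m\).

Finally, blow up further points on each sphere until its square is \(-m\). These points have \(w_p=1\).
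\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:pfmain}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:local}, it suffices to treat simple matroids of rank three that are orientable or representable over \(\C\). Let \(M\) be a counterexample with the fewest elements.

Lemma \ref{lem:crit} gives a stable weight with \(\lambda_i>s/3\) for all \(i\). These conditions are open and invariant under scaling, so we may take all the \(a_i\) to be integer multiples of \(3\). Write \(k=s\) and put
\[
m=\frac k3-1\ge2 .
\]
The integer \(k-2\lambda_i\) is less than \(k/3\), so it is at most \(m\). If \(i\) were dominant in every \(2\)-flat through it, then \eqref{eq:lambda} and stability would give \(\lambda_i=a_i<k/3\), which is false. So Lemma \ref{lem:copies} applies. By stability, \(w_p\le2k/3-1\) for all \(p\), and hence \(2w_p<m+k\).

Let \(\xi=mh+\sum S=(m+k)h-\sum w_pe_p\). This class is orthogonal to the spheres, so \(\xi^2=m\,\xi\cdot h=m(m+k)\). Thus \(\xi\) is in the forward cone and
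\[
\sum_pw_p^2=k(m+k).
\]
To show that \(\xi\in\mC\), we check that \(\zeta\cdot\xi=d(m+k)-2\sum n_pw_p\) is positive for every \(\zeta\) as in \eqref{eq:wall}.
\begin{itemize}
\item If \(d=1\) or \(d=3\), then \(\sum|n_p|\le\sum n_p^2=d\). So \(2\sum n_pw_p<d(m+k)\).
\item If \(d\ge5\), then \(3k=9(m+1)<d^2m\). By Cauchy--Schwarz,
\[
\Big(2\sum n_pw_p\Big)^2\le(d^2+3)\,k(m+k)<d^2(m+k)^2 .
\]
\end{itemize}
Proposition \ref{prop:spheres} now gives \(k\le3m=k-3\), a contradiction.
\end{proof}

\section{Counting flats of rank two}\label{sec:equal}

We first derive a form of the inequality in which the slopes of \(M\) do not appear, and then specialize to equal weights.

\begin{proposition}\label{prop:harmonic}
Let \(M\) be as in Theorem \ref{thm:main}. For every \(\ba\in\R^E_{>0}\),
\[
\sum_{i\in E}\frac{a_i}{\lambda_i}\ge r .
\]
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:slopes} with \(t_0=\mu_1\) and a non-empty maximizer, and repeat with the contraction. This gives flats \(\emptyset=F_0\subset F_1\subset\dots\subset F_p=E\) and numbers \(\nu_1\ge\dots\ge\nu_p>0\) such that \((M|F_q)/F_{q-1}\) is semistable of slope \(\nu_q\). The slopes of \(M/F_{q-1}\) are those of the pieces with index at least \(q\).

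Write \(\nu(i)=\nu_q\) for \(i\in F_q\setminus F_{q-1}\), so that \(\sum_ia_i/\nu(i)=r\). By Lemma \ref{lem:cut}(ii) and Theorem \ref{thm:main},
\begin{equation}\label{eq:tail}
\sum_{i\notin F_{q-1}}a_i\lambda_i\le R(M/F_{q-1})\le\sum_{i\notin F_{q-1}}a_i\nu(i).
\end{equation}
The function \(\nu(i)^{-2}\) is a non-negative combination of the indicator functions of the sets \(E\setminus F_{q-1}\). So \eqref{eq:tail} and the convexity of \(1/x\) give
\[
\sum_i\frac{a_i}{\lambda_i}\ge\sum_i\frac{a_i}{\nu(i)}+\sum_i\frac{a_i\big(\nu(i)-\lambda_i\big)}{\nu(i)^2}\ge r.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:equal}]
Take \(a_i=1\) for all \(i\). Then \(b_{iL}=|L|/2\) and \(\sum_{L\ni i}|L|=N-1+t_i\), so \(2\lambda_i=N+1-t_i\). Part (ii) is now Proposition \ref{prop:harmonic}. In part (i) the weight is semistable, so Theorem \ref{thm:main} gives \(\sum_i\lambda_i=R\le N^2/r\). Since \(\sum_it_i=\sum_L|L|\), this is the stated bound.
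\end{proof}

\end{document}
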